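\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\blk}{\mathsf b}
\DeclareMathOperator{\vac}{vac}
\DeclareMathOperator{\Ent}{Ent}

\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Phase transition and spontaneous chirality in the continuum model of parallel hard squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

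\begin{document}
\maketitle

\begin{abstract}
We prove that the gas of parallel hard squares in the plane, which is the hard-disk model for the maximum norm, has a phase transition.
The positions are continuous, there is no attraction, and the close-packings slide.
At high fugacity, every ergodic Gibbs measure breaks the reflection symmetry: the squares form a pinwheel pattern whose rows are turned, clockwise or counterclockwise, by an angle asymptotic to $(\pi^2/3)^{1/4}(\log z)^{-3/4}$.
We also compute the contribution of this pattern to the high-fugacity expansion of the pressure.
The proof combines a comparison with non-crossing random walks, a procedure for cutting a dense packing at a small cost, and a variational form of the Pirogov-Sinai argument.
\end{abstract}

\tableofcontents

\section{Introduction}

Particles that do nothing but exclude one another are expected to order when they are packed densely enough.
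Simulations have supported this since the 1950s \cite{AW57}, but for hard disks and hard spheres in Euclidean space it is not even known that the Gibbs measure is ever non-unique.

On lattices, there is a general theory.
Jauslin and Lebowitz \cite{JL18} proved crystallization for non-sliding particles that tile the lattice, He and Jauslin \cite{HJ24} removed the tiling condition, and He \cite{He26} has since widened the criterion.
These results require that the close-packings be finite in number.
When they slide, the phase is selected by entropy, and the analysis is much more delicate, as in the proof by Hadas and Peled \cite{HP22} of columnar order for $2\times2$ squares on $\Z^2$.
The motivation given in \cite{HJ24} for the lattice theory is to develop tools for the continuum, where close-packings are never finite in number.

In the continuum, phase transitions are known for non-additive mixtures \cite{Ru71} and for attractive potentials of long range \cite{LMP99,OAI26}.
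For a single species with a hard core only, we know of the work of Bowen, Lyons, Radin and Winkler \cite{BLRW06} on a molecule with a specially designed boundary, and of the recent theorem of Bowen, Michelen and Perkins \cite{BMP26} on disks in the hyperbolic plane.
Orientational order has been proved for Euclidean disks that are constrained to have the neighbor structure of a lattice \cite{Ga14}.
\bigskip

In this paper, we treat one of the classical models in the Euclidean plane, with no modification: identical hard squares with parallel sides.
It has been studied since Zwanzig \cite{Zw56} and Hoover and De Rocco \cite{HD62} as the simplest relative of the hard-disk model, and the usual candidates for its dense phase are a square crystal and a columnar phase \cite{HHB09,BDR12}.
To our knowledge, no phase transition had been proved for it.
We prove that there is one, and that the phase at very high density is neither of these candidates: it is \emph{chiral}.
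Chiral packings of achiral particles have been seen in simulations of rotating polygons \cite{CS13,GQD15}, but we have not found them predicted for parallel squares.

Let us explain the mechanism.
At pressure $P$, the gaps between the squares are of order $1/P$.
The entropy would be largest if each row and each column fluctuated as an independent gas of hard rods, but then diagonal neighbors would overlap.
Suppose that each row is shifted horizontally by $a>0$ relative to the row below it, and each column vertically by $b<0$ relative to the column on its left.
Then four neighboring squares form a pinwheel around a hole of area $|ab|$, which costs $P|ab|$.
In exchange, diagonal neighbors no longer collide, as long as the shifts keep their signs.
The displacements along the rows are thus random walks that may not cross, and this costs $\pi^2/6(Pa)^2$ per particle \cite{Fi84}; likewise for the columns.
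The total,
\begin{equation}\label{heuristic}
P|ab|+\frac{\pi^2}{6(Pa)^2}+\frac{\pi^2}{6(Pb)^2},
\end{equation}
is minimal at $a=-b=\pm(\pi^2/3)^{1/4}P^{-3/4}$.
The two signs are mirror images of each other.

There are three obstacles to making a proof out of this.
First, \eqref{heuristic} is a vanishing correction to the free energy, and it must be established among all packings, including those with vacancies, dislocations and sliding rows.
Second, each phase has massless modes, so no cluster expansion is available.
Third, a droplet of one phase cannot be flipped, since its mirror image does not fit in the space it leaves.
We will show that a wall between the two phases costs roughly $P^{3/4}$ per unit length, and that a packing in one phase can be cut along a suitable line at a cost that is smaller by a power of $P$.
This turns out to be enough.
\bigskip

Our method does not settle the problem for Euclidean disks: it uses the fact that the orientation of the pattern is tied to that of the particles.
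We also do not treat cubes in higher dimensions, and we do not determine the number or the order of the transitions.

The paper is organized as follows.
Section \ref{sec:model} defines the model and states the results.
In Section \ref{sec:gaps}, we compare the model to a system of independent gaps.
In Section \ref{sec:pressure}, we justify \eqref{heuristic} and describe the configurations that nearly attain its minimum.
Section \ref{sec:peierls} contains the cutting procedure and the Peierls condition, and Section \ref{sec:PS} the proof of long-range order.
Two estimates on random walks are deferred to Appendix \ref{app:walks}.

\section{Model and main result}\label{sec:model}

\subsection{The model}

Distances are measured in the maximum norm, $e_1,e_2$ are the unit vectors, and $\norm t$ is the distance from $t$ to $\Z$.
A \emph{configuration} is a set $X\subset\R^2$ of centers such that the squares $x+(-\frac12,\frac12)^2$, $x\in X$, are disjoint.
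A \emph{Gibbs measure} at fugacity $z$ is a law on configurations such that, for every bounded $\Lambda$, the conditional law of $X\cap\Lambda$ given $X\setminus\Lambda$ is the Poisson process of intensity $z$ conditioned on the absence of overlaps.
The pressure $p(z)$ is the limit of $|\Lambda|^{-1}\log\Xi_z(\Lambda)$ over large squares, where $\Xi_z$ is the grand canonical partition function.
Translation-invariant Gibbs measures exist, their ergodic components are Gibbs measures, and the Gibbs measure is unique for small $z$ \cite{De19}.

We parametrize the fugacity by $z=P^2e^P$, so that $P\sim\log z$, and set
\begin{equation}
\varepsilon:=P^{-1/4},\quad
\alpha:=(\pi^2/3)^{1/4},\quad
\theta:=\alpha\varepsilon^3,\quad
f_0:=-2\alpha^2\varepsilon^2.
\end{equation}

\begin{definition}[phase]
For $v\in\R^2$, let $\phi(v)=(\phi_1(v),\phi_2(v))\in(\R/\Z)^2$ be the center nearest to $v$, reduced modulo $\Z^2$.
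If there is no center within distance $1$ of $v$, we set $\phi(v):=0$.
\end{definition}

Thus, $\phi_1(te_2)-\phi_1(0)$ is the horizontal offset between two squares that lie a distance $t$ above one another.

\subsection{Main result}

\begin{theorem}[chirality]\label{thm:main}
There exist $c,z_0>0$ such that the following holds for $z>z_0$.
Every ergodic translation-invariant Gibbs measure $\mu$ has a sign $s\in\{+,-\}$ such that, for all $0\le t\le1/\theta$,
\begin{equation}\label{main}
\left|\E_\mu e^{2\pi i(\phi_1(te_2)-\phi_1(0))}-e^{2\pi is\theta t}\right|
+\left|\E_\mu e^{2\pi i(\phi_2(te_1)-\phi_2(0))}-e^{-2\pi is\theta t}\right|\le P^{-c}.
\end{equation}
Both signs occur, and they are exchanged by reflection.
In particular, the Gibbs measure is not unique.
\end{theorem}

\begin{theorem}[pressure]\label{thm:pressure}
There exists $c>0$ such that, as $z=P^2e^P\to\infty$,
\begin{equation}
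p(z)=P-\frac{2\pi}{\sqrt{3P}}+O(P^{-1/2-c}).
\end{equation}
\end{theorem}

\begin{remark}
By a theorem of Richthammer \cite{Ri07}, all Gibbs measures of this model are translation-invariant.
Theorem \ref{thm:main} therefore applies to every extremal Gibbs measure.
By a linear change of coordinates, the phase transition also occurs for translates of any parallelogram, and in particular for hard disks in the $\ell^1$ norm.
\end{remark}

The proof goes as follows.
We label the squares by the points of a randomly shifted copy of $\Z^2$, which lets us bound the Gibbs weight by a law under which the gaps are independent.
Large deviation estimates for this law show that, outside a set of configurations of small weight, most points have a local sign, and the phase drifts at the rate $\pm\theta$.
The sign cannot change over distances shorter than $P^{5/4}$ without a further cost.
We then divide the plane into blocks slightly larger than this, and call a block good if it has a dominant sign.
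In a good block, the packing can be cut along a line of the appropriate slope and completed so as to end against a hard wall, at a cost much smaller than that of a bad block.
Pieces with hard walls can be moved and reflected freely, and this replaces the spin flip of the Peierls argument.

Throughout, $P$ is large, and $C,c>0$ are constants that may change from line to line.
We write $A\lesssim B$ for $A\le(\log P)^CB$.
We set $\gamma:=P^{-0.99}$, and let $m$ and $t_0$ be the smallest powers of $2$ above $P^{0.001}$ and $P^{0.3}$.
The exponents are not optimized; they are collected in Appendix \ref{app:summary}.
The \emph{mirror image} of a statement is obtained by exchanging the two coordinates, and every estimate below is understood to come with its mirror image.

\section{Comparison with independent gaps}\label{sec:gaps}

\subsection{Some geometric lemmas}

\begin{definition}[residual set]
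A \emph{horizontal gap} is a maximal horizontal segment that meets no square.
Let $H_1$ be the union of the horizontal gaps of length at most $\gamma$, and define $H_2$ in the same way from vertical gaps.
The \emph{residual set} consists of the uncovered points outside $H_1\cup H_2$.
\end{definition}

The set $H_1$ lies in strips of width $\gamma$ along the vertical sides of the squares.
Hence, in a region of bounded diameter,
\begin{equation}\label{thin}
|H_k|\le C\gamma,\quad|H_1\cap H_2|\le C\gamma^2,\quad
|\{\text{heights of the horizontal lines that meet }H_2\}|\le C\gamma.
\end{equation}

\begin{definition}[bonds]
A point $v$ is \emph{occupied} if it lies in a square, whose center we then write as $v+u(v)$.
If $v$ and $v+e_k$ are occupied, the gap between their squares has length $g_k(v):=u_k(v+e_k)-u_k(v)\ge0$.
The bond $\{v,v+e_k\}$ is \emph{linked} if both ends are occupied and $g_k(v)\le\gamma$.
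The \emph{shifts} at $v$ are
\begin{equation}
a(v):=u_1(v+e_2)-u_1(v),\quad b(v):=u_2(v+e_1)-u_2(v).
\end{equation}
At all points, occupied or not, we set $\norm{a(v)}:=\norm{\phi_1(v+e_2)-\phi_1(v)}$ and $\norm{b(v)}:=\norm{\phi_2(v+e_1)-\phi_2(v)}$.
\end{definition}

\begin{lemma}[pinwheels]\label{lem:pinwheel}
Suppose that the four corners of $v+[0,1]^2$ are occupied, and that the four gaps are at most $g$, with $g\ge\gamma$.
If $b<-g$ then $a\ge-g$, and if $b>g$ then $a\le g$.
If $|a|,|b|>g$, then the four squares enclose a rectangle of area at least $(|a|-g)(|b|-g)$ that lies in the residual set.
Different quadruples of squares enclose disjoint rectangles.
\end{lemma}

\begin{proof}
The squares at $v$ and $v+e_1+e_2$ are disjoint, so $a+g_1(v+e_2)\ge0$ or $b+g_2(v+e_1)\ge0$.
The squares at $v+e_1$ and $v+e_2$ are disjoint, so $a\le g_1(v)$ or $b\le g_2(v)$.
This proves the first claim.

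For the second, we may assume that $a>g$ and $b<-g$.
Relative to the center $v+u(v)$, consider
\[
(\tfrac12+g_1(v),\tfrac12+a)\times(\tfrac12+b+g_2(v+e_1),\tfrac12).
\]
A point of this rectangle lies on a horizontal segment joining the squares at $v$ and $v+e_1+e_2$, and on a vertical segment joining the other two.
Both segments have length in $(\gamma,1)$, so no other square meets them.
The point is therefore residual, and it determines the four squares.
\end{proof}

Let $h(v):=(|a(v)|-\gamma)_+(|b(v)|-\gamma)_+$ if the four bonds around $v+[0,1]^2$ are linked, and $h(v):=0$ otherwise.
The points $v$ that give a fixed quadruple have area at most $1$.
So the integral of $h$ over a region is at most the residual area in its $3$-neighborhood.

Near defects, we use a cruder bound.
Let $o_k(v)$ be the supremum of $\norm{\phi_k(v')-\phi_k(v'')}$ over $v',v''$ within distance $10$ of $v$, and let $\rho(v)$ be the residual area within distance $20$ of $v$.

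\begin{lemma}\label{lem:osc}
For every configuration and every $v$, $(o_1(v)-C\gamma)_+(o_2(v)-C\gamma)_+\le C\rho(v)$.
\end{lemma}

\begin{proof}
We may assume that $\rho(v)$ is small.
By \eqref{thin} and Markov's inequality, there is a translate of $\Z^2$ whose points within distance $15$ of $v$ are all occupied, and whose gaps there are all at most $g:=\gamma+C\rho(v)$.
We can choose it so that every square contains one of its points.
Let $a_*,b_*$ be the largest values of $|a|,|b|$ in this patch.
Then $o_1\le C(a_*+g)$ and $o_2\le C(b_*+g)$.
Now, $a$ changes by at most $g$ in a horizontal step, and $b$ by at most $g$ in a vertical step.
So $|a|\ge a_*-Cg$ and $|b|\ge b_*-Cg$ where the row of $a_*$ meets the column of $b_*$.
By Lemma \ref{lem:pinwheel}, $(o_1-Cg)_+(o_2-Cg)_+\le C\rho(v)$.
Since $o_k\le1$, we may replace $g$ by $\gamma$.
\end{proof}

\subsection{The comparison inequality}

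Let $\lambda$ be the measure $\sum_NP^{2N}dx_1\cdots dx_N/N!$ on finite sets of centers.
Given a bounded region $D$, let $\vac(D)$ be the uncovered area, and $R(D)$ the residual area, among the points at distance at least $1$ from $D^c$.
Both depend only on $X\cap D$.
Let $D^\partial$ be the area of the $4$-neighborhood of $\partial D$.

\begin{definition}[weights]
The \emph{weight} of a set $\mathcal A$ of configurations with centers in $D$, and the \emph{hard-wall partition function} of $D$, are
\begin{equation}
W(D;\mathcal A):=\int_{\mathcal A}e^{-P\vac(D)}d\lambda,\qquad
Z(D):=\int_{\text{all squares inside }D}e^{-P(|D|-|X|)}d\lambda,
\end{equation}
where overlaps are excluded.
We write $W(D)$ for the weight of all configurations.
\end{definition}

Note that $e^{P|D|}Z(D)$ is the usual partition function at fugacity $z$, and that $Z(D)\le W(D)$.
For disjoint regions,
\begin{equation}\label{mult}
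Z(D\cup D')\ge Z(D)Z(D'),\qquad W(D\cup D';\mathcal A\cap\mathcal A')\le W(D;\mathcal A)W(D';\mathcal A').
\end{equation}

Fix $w\in[0,1)^2$, and call the points of $w+\Z^2$ within distance $1$ of $D$ \emph{sites}.
In this subsection, bonds within distance $2$ of $D^c$ are not counted as linked.
The \emph{pattern} of a configuration is its list of occupied sites and linked bonds, and $n_w$ is the number of bonds that touch a site and are not linked.

\begin{definition}[reference law]
Given a pattern, the \emph{reference law} of $u$ is the following.
If the bond $\{v-e_k,v\}$ is linked, then $u_k(v)-u_k(v-e_k)$ is exponential with mean $1/P$.
Otherwise, $u_k(v)$ is uniform on $(-\frac12,\frac12)$.
All these variables are independent.
A family $(F_w)$ of functions of the pattern and of $u$ is \emph{admissible} if $\E e^{F_w}\le1$ under the reference law, for every $w$ and every pattern.
\end{definition}

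By H\"older's inequality, an average of admissible families is admissible.

\begin{proposition}\label{prop:compare}
For every configuration,
\begin{equation}\label{breaks}
\int n_w\,dw\le C\left(R(D)/\gamma+\gamma|D|+D^\partial\right).
\end{equation}
If $F$ is admissible and $\Psi:=(1-P^{-0.009})PR(D)+\int F_w\,dw$, then
\begin{equation}\label{compare}
\int e^{-P\vac(D)+\Psi}d\lambda\le\exp\left(P^{-0.9}|D|+CD^\partial\log P\right).
\end{equation}
\end{proposition}

\begin{proof}
If a horizontal bond away from $\partial D$ is not linked, then one of its ends is uncovered, or it meets $H_2$, or it contains a residual length greater than $\gamma$.
Together with \eqref{thin}, this gives \eqref{breaks}.

For fixed $w$, almost surely every square contains exactly one site.
So $X$ is determined by its occupied sites and by $u$, and in these variables $\lambda$ is $P^{2|X|}$ times Lebesgue measure.
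Choose a pattern at random, by leaving each site unoccupied with probability $1/P$, and each bond between occupied sites unlinked with probability $1/P$.
Then sample $u$ from the reference law.
Let $q_w(X)$ be the density, with respect to $\lambda$, of obtaining the pattern and the variables $u$ of $X$.
Then $\int q_we^{F_w}d\lambda\le1$, and
\[
\log q_w(X)\ge-P\sum_{\text{linked}}g_k(v)-Cn_w\log P-C(|D|+D^\partial)/P.
\]
By Jensen's inequality,
\[
\int\exp\left(\int(\log q_w+F_w)\,dw\right)d\lambda\le1.
\]
A given horizontal gap lies on a bond $\{v,v+e_1\}$ with occupied ends for a set of abscissas $v_1$ of length at most $1$.
So the average over $w$ of the sum of the linked horizontal gaps is at most the area of $H_1$.
By \eqref{thin},
\[
\int\sum_{\text{linked}}g_k(v)\,dw\le\vac(D)-R(D)+C\gamma^2|D|.
\]
We conclude by \eqref{breaks}, since $C\gamma^{-1}\log P\le P^{1-0.009}$.
\end{proof}

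\subsection{A priori estimates}

In the rest of this section and in the next, $Q$ is a square with sides parallel to the axes and of length between $P$ and $P^{1.3}$.
For a function or a set of points, $\av\cdot$ denotes $|Q|^{-1}$ times its integral over the points $v$ at distance at least $P^{0.9}$ from $Q^c$.
If the quantity involves a segment longer than $P^{0.8}$, we only include those $v$ for which the segment stays in that region.
Each estimate will use earlier ones at points within distance $CP^{0.8}$, so we let the margin $P^{0.9}$ grow by a bounded factor from one statement to the next, without further mention.

For an integer $n\ge1$, let
\begin{equation}
S_n(v):=\max_{j\le n}\Big|\sum_{i<j}(Pg_1(v+ie_1)-1)\Big|,\qquad
G_n:=\left(\min(S_n^2/n,S_n)-\log^2P\right)_+,
\end{equation}
where the sum runs over the linked bonds only.

\begin{lemma}[regular configurations]\label{lem:regular}
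Outside a set of weight at most $e^{-9\varepsilon^2|Q|}$, the configurations in $Q$ are \emph{regular}, in the sense that, for all $1\le B\le P$ and all $n$,
\begin{gather}
R(Q)\lesssim\theta^2|Q|,\qquad\av{\text{a bond at $v$ is not linked}}\lesssim P^{-0.51},\label{reg1}\\
\av{\norm{a(v+2ke_2)}\le B/P\text{ for }k=0,1,2}\lesssim\varepsilon^2B^2,\label{reg2}\\
\av{G_n}\lesssim\varepsilon^2n.\label{reg3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{compare}, for each admissible $F$, the set where $\Psi>10\varepsilon^2|Q|$ has weight at most $e^{-9.5\varepsilon^2|Q|}$.
We exclude this set for $F=0$ and for the polynomially many families below, with $B$ a power of $2$.
The choice $F=0$ and \eqref{breaks} give \eqref{reg1}.

Split the rows into groups of six, and each group into maximal stretches along which all six rows are linked.
The number of stretches, and of columns of a group that belong to no stretch, is at most $Cn_w$.
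Along a stretch, $(Pa(v+2ke_2))_{k=0,1,2}$ is a three-dimensional random walk under the reference law.
Let $N$ be its number of visits to the cubes of radius $B$ centered in $\{-P,0,P\}^3$.
From any starting point,
\[
\E N\le C+C\sum_{j\ge1}\min(1,B^3j^{-3/2})\le C'B^2.
\]
By the Markov property, $\E N^k\le k!(C'B^2)^k$, and so $\E e^{N/2C'B^2}\le2$.
Hence, the sum over the stretches of $N/2C'B^2-1$ is admissible, as is its average over the six ways of grouping the rows.
This gives \eqref{reg2}.

Finally, Bernstein's maximal inequality gives $\E e^{cG_n}\le e^{1/P}$.
We sum $cG_n-1/P$ over disjoint segments of $n$ bonds and average over the $n$ ways of choosing the segments, which gives \eqref{reg3}.
\end{proof}

The next lemma says that $\phi_1$ varies slowly in the horizontal direction, even across defects.
Let
\begin{equation}
\Delta_n(v):=\max_{i\le n}\norm{\phi_1(v+ie_1)-\phi_1(v)-i/P},
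\end{equation}
and let $\Delta_n'$ be its mirror image.

\begin{lemma}[rigidity]\label{lem:rigid}
In a regular configuration, $\av{o_k}\lesssim P^{-0.46}$, and
\begin{align}
\av{\Delta_n}&\lesssim\sqrt n/P&&\text{if }n\le P^{1/2},\label{rig1}\\
\av{\Delta_n>y/P}&\lesssim\varepsilon^2n^2/y^2+P^{-0.45}n/y&&\text{if }\sqrt n\log^2P\le y\le n.\label{rig2}
\end{align}
\end{lemma}

\begin{proof}
By the mirror image of \eqref{reg2} with $B=P^{0.02}$, $o_2\ge B/P$ outside a set of average $\lesssim P^{-0.46}$.
Where this holds, Lemma \ref{lem:osc} gives $o_1\le C\gamma+C\rho P/B$.
Since $\av\rho\lesssim P^{-3/2}$, the first claim follows.

Let $J(v):=1/P+\norm{\phi_1(v+e_1)-\phi_1(v)}$ if $\{v,v+e_1\}$ is not linked, and $J(v):=0$ otherwise.
Then
\[
\Delta_n(v)\le S_n(v)/P+\sum_{i<n}J(v+ie_1).
\]
By \eqref{thin}, the points $v$ for which the bond meets $H_2$, or has an end in $H_1$, fill an area at most $C\gamma$ of each unit cell.
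Their contribution to the average of the increment of $\phi_1$ is at most $C\gamma\av{o_1}$.
For any other unlinked bond, either an end is residual, or the increment is bounded by the residual length on the bond.
Therefore, by \eqref{reg1}, $\av J\lesssim P^{-1.45}$.
Both estimates now follow from \eqref{reg3} and Markov's inequality, because $S_n>y/2$ implies $G_n\ge y^2/8n$.
\end{proof}

\begin{definition}[local sign]\label{def:sign}
A point $v$ has \emph{sign $s=\pm$ at scale $r$} if the bonds from $v$ to $v+re_2$ and from $v$ to $v+re_1$ are linked, and
\begin{align}
sa(v+je_2)&\ge-6\gamma\quad(0\le j<r),&r^{3/2}/P&\le s\sum_{j<r}a(v+je_2)\le\tfrac14,\label{signv}\\
-sb(v+je_1)&\ge-6\gamma\quad(0\le j<r),&r^{3/2}/P&\le-s\sum_{j<r}b(v+je_1)\le\tfrac14.\label{signh}
\end{align}
We write $s(v)$ for the sign at scale $\lfloor P^{0.4}\rfloor$, with $s(v):=0$ if there is none.
\end{definition}

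Note that the sign is reversed in the mirror image.

\begin{lemma}\label{lem:sign}
In a regular configuration, for integers $P^{0.1}\le r\le P^{1/2}$ and $0\le n\le P^{0.8}$,
\begin{gather}
\av{v\text{ has no sign at scale }r}\lesssim\varepsilon^2r,\label{sign1}\\
\av{s(v)=0\text{ or }s(v+ne_1)\ne s(v)}\lesssim P^{-0.1}.\label{sign2}
\end{gather}
\end{lemma}

\begin{proof}
Let $B:=4\sqrt r\log^2P$.
By Lemma \ref{lem:regular} and Markov's inequality, the following conditions and their mirror images hold outside a set of average $\lesssim\varepsilon^2r$.
\begin{enumerate}
\item All bonds in $v+[0,5]\times[0,r+5]$ are linked.
\item For some $k\in\{0,1,2\}$, $|b(v+2ke_1)|>B/P$, and the mirror image of $S_r$ is at most $B/4$ on each of the six columns.
\item The event in \eqref{reg2} holds for at most half of the points $v+je_2$, $j<r$.
\item $\sum_{i\le4}\sum_{j<r}h(v+ie_1+je_2)\le B/100P$.
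\end{enumerate}
Let $-s$ be the sign of $b(v+2ke_1)$.
By 1 and 2, $-sb\ge B/2P$ all along the column of $v+2ke_1$.
By Lemma \ref{lem:pinwheel}, $sa\ge-\gamma$ on that column, and hence $sa\ge-6\gamma$ on the column of $v$.
By 3, at least $r/7$ of the latter shifts exceed $B/P$ in absolute value, which gives the lower bound in \eqref{signv}.
The upper bound follows from 4.
In the same way, \eqref{signh} holds for some sign.
That sign is $s$, because $-sb(v+2ke_1)>6\gamma$.
This proves \eqref{sign1}.

Now, let $r=\lfloor P^{0.4}\rfloor$.
If $v$ and $v+ne_1$ have opposite signs, then, by \eqref{signv}, the values of $\phi_1(\cdot+re_2)-\phi_1(\cdot)$ at these two points differ by at least $2r^{3/2}/P$ modulo $1$.
So $\Delta_n\ge r^{3/2}/P$ at $v$ or at $v+re_2$.
Since $\Delta_n$ increases with $n$, we conclude by \eqref{rig2} with $n=\lfloor P^{0.8}\rfloor$ and $y=r^{3/2}/2$.
\end{proof}

\section{High-fugacity expansion}\label{sec:pressure}

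\subsection{Upper bound}

Let $m^2\bar\rho(v)$ be the residual area in $v+[-20,m+20]^2$.

\begin{proposition}[typical configurations]\label{prop:upper}
We have $\log W(Q)\le(f_0+m^{-0.9}\varepsilon^2)|Q|$.
Moreover, for $m^{-1/6}\le\eta\le1$, there is a set of regular configurations, called \emph{$\eta$-typical}, whose complement has weight at most $\exp((f_0-\eta^3\varepsilon^2)|Q|)$, and on which
\begin{equation}\label{equi}
\av{(\bar\rho-\theta^2)_+}\lesssim\eta\theta^2.
\end{equation}
In an $\eta$-typical configuration, there is a set of points $\mathcal G$ with $\av{\mathcal G^c}\lesssim\eta$ on which
\begin{equation}\label{step}
\norm{\phi_2(v+me_1)-\phi_2(v)+s(v)m\theta}\le\eta m\theta.
\end{equation}
\end{proposition}

\begin{proof}
Let $n_*:=m^3\lceil P^{1/2}\rceil$.
A \emph{bundle} consists of $n_*$ consecutive horizontal bonds in each of $m+1$ consecutive rows.
Call it \emph{ordered} if these bonds are linked and if, for some sign $s$, all but at most $P^{0.45}$ of its columns satisfy $sa\ge-6\gamma$ between any two of its consecutive rows.
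Here, the columns of a bundle are those of the right ends of its bonds.
Let
\[
\bar a(v):=\frac{\varepsilon P}m\Big|\sum_{j<m}a(v+je_2)\Big|,\qquad
V(v):=\frac{\pi^2}6\,\frac{(m-1)^3\varepsilon^2}{(m\bar a(v)+1)^2},
\]
and let $\bar b$ be the mirror image of $\bar a$.
To a bundle, we associate the sum of $V$ along its bottom row if it is ordered, and $0$ otherwise, and we subtract $Cm\log P$ in both cases.

Under the reference law, the variables $Pu_1(v+ie_1+je_2)-i$ in a linked bundle are independent random walks in $i$.
Conditionally on everything to the left of the bundle, their initial values have density at most $1$.
By Lemma \ref{lem:walkupper}, summing over a family of disjoint bundles gives an admissible functional.
Its mirror image depends on $u_2$ only, so the sum of the two is admissible.
We let $F$ be the average of this sum over the ways of tiling the lattice with bundles.

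Let $\mathcal O$ be the set of points $v$ such that $s(v)\ne0$, all the bundles whose bottom row contains $v$ are ordered, and the mirror image of this holds.
In a regular configuration, by \eqref{reg1}, \eqref{sign2} and Markov's inequality,
\[
\av{\mathcal O^c}\lesssim mn_*P^{-0.51}+n_*P^{-0.1}/P^{0.45}\le1/m.
\]
If $v\in\mathcal O$, then all bonds in $v+[0,m]^2$ are linked.
In this square, $a$ varies by at most $m\gamma$ along rows, and $b$ by at most $m\gamma$ along columns.
So the mean $\bar h(v)$ of $h$ over its $m^2$ plaquettes satisfies
\begin{equation}\label{hbar}
P\bar h\ge\varepsilon^2(\bar a-\tfrac1m)_+(\bar b-\tfrac1m)_+.
\end{equation}
Since $R(Q)\ge\av{\bar h}|Q|$, the function $\Psi$ of Proposition \ref{prop:compare} satisfies
\begin{equation}\label{psi}
\frac\Psi{\varepsilon^2|Q|}\ge\Big(1-\frac Cm\Big)\av{\mathbf 1_{\mathcal O}\left((\bar a-\tfrac1m)_+(\bar b-\tfrac1m)_++\frac{\pi^2/6}{(\bar a+\frac1m)^2}+\frac{\pi^2/6}{(\bar b+\frac1m)^2}\right)}-\frac Cm.
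\end{equation}
The function $xy+\frac{\pi^2}6(x^{-2}+y^{-2})$ has a unique and nondegenerate minimum $2\alpha^2$ at $x=y=\alpha$, and tends to infinity at the boundary of the quadrant and at infinity.
So the inner bracket in \eqref{psi} is at least
\[
2\alpha^2-C/m+c\min\left(1,(\bar a-\alpha)^2+(\bar b-\alpha)^2\right).
\]
In particular, $\Psi\ge(2\alpha^2-m^{-0.95})\varepsilon^2|Q|$ on regular configurations.
With \eqref{compare} and Lemma \ref{lem:regular}, this gives the bound on $W(Q)$.

Call a regular configuration $\eta$-typical if $\Psi\le(2\alpha^2+2\eta^3)\varepsilon^2|Q|$.
The bound on the weight of the complement follows in the same way.
Let $\mathcal G$ be the set of $v\in\mathcal O$ where $\bar a$ and $\bar b$ are within $\eta$ of $\alpha$.
By \eqref{psi}, $\av{\mathcal G^c}\lesssim\eta$.
On $\mathcal G$, the sum $\sum_{j<m}b(v+je_1)$ has sign $-s(v)$ by \eqref{signh}, which gives \eqref{step}.

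Finally, the points of $\mathcal G$ show that $\int F_w\,dw\ge\alpha^2\varepsilon^2|Q|$ up to an error $\lesssim\eta\varepsilon^2|Q|$.
Since $P\theta^2=\alpha^2\varepsilon^2$, the bound on $\Psi$ yields $\av{\bar\rho}-\theta^2\lesssim\eta\theta^2$.
On the other hand, $\bar\rho\ge\bar h\ge(1-C\eta)\theta^2$ on $\mathcal G$, by \eqref{hbar}.
These two facts imply \eqref{equi}.
\end{proof}

\begin{corollary}\label{cor:upper}
If the boundary of a bounded region $D$ is contained in a union of segments, each of length at least $P$, and of total length $L$, then
\begin{equation}
\log W(D)\le(f_0+m^{-0.9}\varepsilon^2)|D|+P^{0.6}L.
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:upper} to those squares of a grid of mesh $P$ that lie in $D$.
What remains has area at most $CPL$, and we apply \eqref{compare} to it with $F=0$.
\end{proof}

\subsection{Lower bound}

The pinwheel pattern of sign $+$ is based on the lattice $M\Z^2$, where
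\begin{equation}
Me_1:=(1+1/P,-\theta),\qquad Me_2:=(\theta,1+1/P).
\end{equation}
Note that $M$ commutes with the rotation by $\pi/2$, and that $\det M=1+2/P+\theta^2+1/P^2$.

\begin{lemma}[tilted rectangles]\label{lem:lower}
Let $n_1,n_2\ge t_0$ be integers, let $|d|\le\min(\frac12,n_2/4P)$, and let $D:=M([0,n_1]\times[0,n_2+d])$.
Then
\begin{equation}
\log Z(D)\ge\left(f_0-C\varepsilon^2/m\right)|D|-CP^{1/4}(n_1+n_2)-CP^2d^2n_1/n_2.
\end{equation}
\end{lemma}

\begin{proof}
Let $A:=P\theta$, $\kappa_1:=1-20A/n_1$ and $\kappa_2:=1+(Pd-20A)/n_2$.
For $0\le i<n_1$ and $0\le j<n_2$, place a square at
\[
(x_{ij},y_{ij}):=M\big(i+\tfrac12,j+\tfrac12\big)+\Big(10\theta-\frac{20\theta i}{n_1}+\frac{\xi_j(i)}P,\ 10\theta+\frac{(d-20\theta)j}{n_2}+\frac{\xi_i'(j)}P\Big).
\]
Here, the $\xi_j$ and the $\xi_i'$ are independent random walks started uniformly in $[-A/10,A/10]$, whose steps are centered exponential variables with scales $\kappa_1$ and $\kappa_2$.
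Then $x_{i+1,j}-x_{ij}-1$ and $y_{i,j+1}-y_{ij}-1$ are exponential, with means $\kappa_1/P$ and $\kappa_2/P$.

We require that $x_{ij}$ increase with $j$, that $y_{ij}$ decrease with $i$, and that each walk stay within $mA$ of $0$ and end within $A$ of $0$.
Then the squares are disjoint: they are separated horizontally if $i'>i$ and $j'\ge j$, and vertically if $j'>j$ and $i'\le i$.
They lie in $D$, because a square has half-width at most $\frac12+\theta$ in the coordinates $M^{-1}v$, and the terms proportional to $\theta$ leave this much room.
Different walks give different configurations.

By Lemma \ref{lem:walklower}, the logarithm of the probability of these requirements is at least
\[
-\left(\tfrac12(\kappa_1^2+\kappa_2^2)\alpha^2+C/m\right)\varepsilon^2n_1n_2-CA(n_1+n_2).
\]
On this event, the density of the positions with respect to $\lambda$ is at most $(e^2\kappa_1\kappa_2)^{-n_1n_2}e^{CA(n_1+n_2)}$.
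The uncovered area is given by
\[
P(|D|-n_1n_2)=n_1n_2(2+\alpha^2\varepsilon^2+1/P)+Pn_1d+O(n_1).
\]
We combine these three facts, and use $\log\kappa\ge\kappa-1-C(\kappa-1)^2$ and $\varepsilon^2|\kappa-1|\le\varepsilon^4+(\kappa-1)^2$.
The terms $2n_1n_2$ and $Pn_1d$ cancel, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
The quantity $p(z)-P$ is the limit of $|D|^{-1}\log Z(D)$ over large squares, tilted or not.
By Corollary \ref{cor:upper} and Lemma \ref{lem:lower}, it equals $f_0+O(m^{-0.9}\varepsilon^2)$.
\end{proof}

\subsection{The drift of the phase}

We now extend \eqref{step} to long distances.
The difficulty is that the rare points outside $\mathcal G$ could carry large shifts, as happens when one column slides past another.
The idea is that such a slip opens a hole at every row, because the columns are tilted, and that \eqref{equi} leaves little room for additional holes.

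\begin{lemma}\label{lem:drift}
Consider an $\eta$-typical configuration.
Let $t$ be a multiple of $m$ with $t_0\le t\le\eta^{-1/3}/\theta$, and let $\nu:=\theta t$.
Then
\begin{gather}
\av{\norm{\phi_2(v+te_1)-\phi_2(v)+s(v)\nu}}\lesssim\eta^{1/2}(\nu^{2/3}+\nu^{4/3}),\label{drift}\\
\av{\min\Big(1,\sum_{i<t_0}\norm{b(v+ie_1)}\Big)}\lesssim P^{-0.3}.\label{short}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be any set of points with $\av{\mathcal B}\lesssim\eta$.
Write $v_i:=v+ie_1$, and set
\[
T(v):=\sum_{k<t/m}\mathbf 1_{\mathcal B}(v_{km})\sum_{i<m}\norm{b(v_{km+i})}.
\]
We claim that
\begin{equation}\label{claim}
\av{\min(1,T)}\lesssim\eta^{1/2}(\nu^{2/3}+\nu^{4/3}).
\end{equation}
Taking $\eta=1$, $t=t_0$ and $\mathcal B=Q$ gives \eqref{short}.
Taking $\mathcal B=\mathcal G^c$ gives \eqref{drift}, since the remaining terms have average $\lesssim\eta\nu+P^{-0.1}\nu$, by \eqref{step} and \eqref{sign2}.

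To prove \eqref{claim}, let $r:=\lfloor\eta t^{2/3}\rfloor$, which lies in $[P^{0.19},P^{1/2}]$, and let $\tau:=r^{3/2}/2P$.
Suppose that $v$ has a sign at scale $r$, and that $\Delta_t\le\tau/2$ at both $v$ and $v+re_2$.
By \eqref{sign1} and \eqref{rig2}, this fails on a set of average
\[
\lesssim\varepsilon^2r+P^{-0.44}\lesssim\eta\nu^{2/3}.
\]
When it holds, $\norm{\phi_1(v_i+re_2)-\phi_1(v_i)}\ge\tau$ for every $i\le t$.
Since $\tau/r$ is much larger than $\gamma$, this implies
\[
\sum_{j<r}\left(o_1(v_i+je_2)-C\gamma\right)_+\ge\tau/2.
\]
Furthermore, $o_2(v_i+je_2)\ge\norm{b(v_i)}-E_i$ for all $j<r$, where $E_i:=\Delta_r'(v_i)+\Delta_r'(v_{i+1})$.
Summing Lemma \ref{lem:osc} over $j$, we obtain
\[
\norm{b(v_i)}\le E_i+C\gamma+\frac C\tau\sum_{j<r}\rho(v_i+je_2).
\]
The sum of $\rho$ over an $m\times m$ array of points is at most $Cm^2(\theta^2+(\bar\rho-\theta^2)_+)$.
Therefore, by \eqref{rig1}, \eqref{equi} and $\av{\mathcal B}\lesssim\eta$, the average of $T$ over these points $v$ is
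\[
\lesssim t\left(\frac{\sqrt r}P+\frac r\tau\eta\theta^2\right)\lesssim\eta^{1/2}\nu^{4/3}+\eta^{1/2}\nu^{2/3}.\qedhere
\]
\end{proof}

\begin{lemma}[persistence of the sign]\label{lem:persist}
In an $\eta$-typical configuration, for every $y\in\R^2$ with $|y|\le4P^{5/4}$,
\begin{equation}
\av{s(v)=0\text{ or }s(v+y)\ne s(v)}\lesssim\eta^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $t$ in Lemma \ref{lem:drift} with $\frac15\le\nu\le\frac14$.
Outside a set of average $\lesssim\eta^{1/2}$, the drift $\phi_2(v+te_1)-\phi_2(v)$ is within $1/100$ of $-s(v)\nu$, and so determines $s(v)\ne0$.
Now, shift $v$ vertically by at most $n:=\lfloor\eta^{1/4}P^{5/4}\rfloor$.
The drift changes by at most $\Delta_n'(v)+\Delta_n'(v+te_1)$, plus two values of $o_2$ for the fractional part of the shift.
By Lemma \ref{lem:rigid}, this is less than $1/10$ outside a set of average $\lesssim\eta^{1/2}$.
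Horizontal shifts are the mirror image of this, and $y$ is a sum of $C\eta^{-1/4}$ such shifts.
\end{proof}

\section{Peierls condition}\label{sec:peierls}

Let $\chi:=P^{-10^{-6}}$, and let $\ell_*$, $\ell_0$ and $\ell$ be the smallest powers of $2$ above $P\log^2P$, $P^{5/4}$ and $\chi^{-150}\ell_0$.
Costs will be measured in the unit
\begin{equation}
\mathsf u:=\varepsilon^2\ell_0\ell,
\end{equation}
which is of order $P^{3/4}\ell$.

\subsection{Cutting a packing}

A \emph{tile} is a translate of $M[0,\ell]^2$, and a \emph{polygon} is a finite union of tiles from a common grid.
For a polygon $K$, we denote its area by $|K|$, its number of tiles by $\#K$, and the number of tile sides on its boundary by $|\partial K|$.

Merely deleting the squares that cross $\partial K$ would cost about $P$ per unit length, which is too much.
Instead, we cut between the rows of the packing, and then bridge the distance to $\partial K$ with slightly compressed rectangles.
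These become wider away from the cut, as in the branching constructions of Kohn and M\"uller \cite{KM94}.

\begin{definition}[profile and cost]\label{def:cost}
Let $T$ be a tile, and use the coordinates $q=M^{-1}v+\mathrm{const}$ in which $T=[0,\ell]^2$.
Split its bottom side into the intervals $I_k:=[kt_0,(k+1)t_0]$.
Let $v_k$ be the point with $q=(kt_0,0)$, and let $\Phi_k:=\phi_2(v_k)-v_k\cdot e_2$ modulo $1$.
Let $\omega_k$ be the largest value of $\norm{q_2(x)-\Phi_k}$ over the centers $x$ within distance $5$ of $I_k$, or $0$ if there are none.
The \emph{profile} $y_k\in(-2,-1]$ is obtained by rounding $\Phi_k+\frac12+\omega_k+2\theta$ up to a multiple of $1/\lceil P\rceil$ and reducing modulo $1$.
The cost of the side is
\begin{equation}\label{cost}
Pt_0\sum_k\omega_k+P^{9/8}\sum_{j\ge0}\sum_k\sqrt{2^jt_0}\;\norm{y_{2k2^j}-y_{(2k+1)2^j}},
\end{equation}
where the sums run over the indices that occur.
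The other three sides are treated in the same way, after a rotation.
The \emph{cost} $\mathcal C(T)$ is $(\log P)^{C_0}$ times the sum of the costs of the four sides and of $P^{0.7}\ell+P^2+m^{-0.9}\varepsilon^2\ell^2$, where $C_0$ is a large constant.
\end{definition}

Note that $\mathcal C(T)\le P^3$ for every configuration.
The \emph{strips} of a side are the sets $I_k\times[y_k,0]$, for the intervals $I_k\subset[\ell_*,\ell-\ell_*]$.

\begin{lemma}[filling]\label{lem:fill}
If $T'$ is the union of $T$ and of the strips of some of its sides, then $\log Z(T')\ge f_0|T|-\frac13\mathcal C(T)$.
\end{lemma}

\begin{proof}
We decompose $T'$ into rectangles, and use \eqref{mult} and Lemma \ref{lem:lower}.
Split the quadrant $[0,\ell/2]^2$ into $[0,\ell_*]^2$ and, for each power of two $L\in[\ell_*,\ell/4]$, three squares of side $L$.
Do the same at the other corners.
This gives $O(\log P)$ squares, each of which touches at most one side of $T$, except for those at the corners.
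Squares without strips are handled directly by Lemma \ref{lem:lower}, with $d=0$.

Consider a square $[L,2L]\times[0,L]$ together with its strips.
We fill it from below with \emph{towers} standing on dyadic intervals.
The top of a tower will always be flat, and congruent modulo $1$ to the leftmost value of the profile under it.
Initially, the towers have width $t_0$, are empty, and have their tops at $y_k$.
Given two adjacent towers of width $t$, with tops $y$ and $y'$, let $d:=\norm{y-y'}$ and
\[
n:=\left\lceil\min\Big(P^{7/8}\sqrt t\,d,\frac L{8\log_2P}\Big)+4Pd\right\rceil+t_0.
\]
We put a rectangle on each of them so as to reach the lowest level that is at least $\max(y,y')+n$ and congruent to $y$.
This merges them into one tower of width $2t$.
The left rectangle has integer sides.
For the right one, the last term in Lemma \ref{lem:lower} is at most
\[
CP^2d^2t/n\le CP^{9/8}\sqrt t\,d+CP^2(t/L)\log P.
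\]
There are at most $\log_2P$ generations, and $L\ge\ell_*$, so the final tower has height less than $L/2$.
One more rectangle, for which the last term in Lemma \ref{lem:lower} is at most $CP^2$, completes the square.

It remains to bound the perimeters.
In each generation, the widths of the rectangles add up to $L$, and their heights add up to at most $2\sum(n+1)$, summed over all mergers.
Since $t\ge t_0$,
\[
P^{1/4}\sum(n+1)\le CP^{9/8}\sum\sqrt t\,d+CP^{1/4}L.
\]
All these errors are accounted for in $\mathcal C(T)$.
\end{proof}

Let $\mu$ be a law on configurations that has a bounded density with respect to $\lambda$ in bounded regions.
If $\varrho_S$ is the density of $X\cap S$, we set
\begin{equation}
\Ent_\mu(S):=-\int\varrho_S\log\varrho_S\,d\lambda,\qquad
\mathcal F_\mu(S):=\Ent_\mu(S)-P\,\E_\mu[\text{uncovered area in }S].
\end{equation}
The Gibbs variational inequality gives $\mathcal F_\mu(S)\le\log W(S)$.
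Since $\lambda$ is a product over disjoint regions, $\mathcal F_\mu$ is subadditive, and it satisfies Shearer's inequality \cite{CGFS86}: if the sets $S_i\subset S$ cover each point of $S$ exactly $k$ times, then
\begin{equation}\label{shearer}
\sum_i\mathcal F_\mu(S_i)\ge k\mathcal F_\mu(S).
\end{equation}

\begin{proposition}[cutting]\label{prop:cut}
For every polygon $K$ and every such $\mu$,
\begin{equation}
\log Z(K)\ge\mathcal F_\mu(K)-\sum_T\E_\mu\,\mathcal C(T),
\end{equation}
where the sum runs over the tiles of $K$ that have a side on $\partial K$.
\end{proposition}

\begin{proof}
Let $K^\circ$ be the union of the other tiles of $K$.
Every side of $\partial K^\circ$ is a side of one of the tiles $T$ in the sum.
Remove the corresponding strips from $K^\circ$, and call the result $K_y$, where $y$ denotes the collection of all the profiles.
Keep the squares that are contained in $K_y$, and delete the others.

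Let us bound the area of $K_y$ covered by deleted squares.
Near the ends of a side, it is at most $C\ell_*$.
Under an interval $I_k$, there are at most $C$ deleted squares that cross the lines through the ends of $I_k$.
Any other deleted square $x$ crosses the level $y_k$.
If $\omega_k<1/10$, then, by the choice of $y_k$, this forces $q_2(x)\ge y_k+\frac12-2\omega_k-3\theta$, so the square lies above the level $y_k-2\omega_k-4\theta$.
In all cases, the area in question under $I_k$ is at most $C(\omega_k+\theta)t_0+C$.

The profile $y$ takes at most $P^{C\ell|\partial K^\circ|}$ values.
The deleted squares with centers in $K^\circ$ lie within distance $4$ of $\partial K^\circ$, and the $\lambda$-measure of all their possible arrangements obeys the same bound.
We condition on $y$ and apply the variational inequality to the squares that are kept.
This gives
\[
\mathcal F_\mu(K^\circ)\le\E_\mu\log Z(K_y)+\tfrac13\sum_T\E_\mu\,\mathcal C(T).
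\]
By \eqref{mult} and Lemma \ref{lem:fill}, $\log Z(K)\ge\log Z(K_y)+\sum_T(f_0|T|-\frac13\mathcal C(T))$.
Finally, by Corollary \ref{cor:upper}, $\mathcal F_\mu(T)\le f_0|T|+\frac13\E_\mu\,\mathcal C(T)$.
We conclude by subadditivity.
\end{proof}

\subsection{Good and bad blocks}

The \emph{blocks} are the cells of the grid $\ell\Z^2$, which is parallel to the axes.
We identify them with the points of $\Z^2$, and measure distances between them accordingly.
For a block $\blk$, let $Q_\blk$ be the union of the nine blocks within distance $1$ of it.
A \emph{small square} is a square of side $2\ell_0$ with corners in $\ell_0\Z^2$.
It is \emph{pure} if, among its points at distance at least $P^{0.9}$ from its boundary, at least $90\%$ have the same nonzero sign $s(v)$.

\begin{definition}[good block]
A block $\blk$ is \emph{good} if the configuration in $Q_\blk$ is $\chi^{48}$-typical, and at most $\chi^4\ell/\ell_0$ of the small squares in $Q_\blk$ are not pure.
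Otherwise, it is \emph{bad}.
\end{definition}

This depends only on $X\cap Q_\blk$, and is invariant under the exchange of the coordinates.

\begin{proposition}[Peierls condition]\label{prop:peierls}
The following hold.
\begin{enumerate}
\item $\log W(Q_\blk;\blk\text{ is bad})\le f_0|Q_\blk|-c\chi^7\mathsf u$.
\item A good block has a sign $s$, such that $s(v)=s$ on all but a fraction $\lesssim\chi^8$ of $Q_\blk$.
In particular, good blocks within distance $2$ of each other have the same sign.
\item If $\blk$ is good with sign $+$, then the mean of $\mathcal C(T)$ over the tiles $T$ whose center is uniformly distributed in $\blk$ is $\lesssim\chi^8\mathsf u$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. By Proposition \ref{prop:upper}, failing to be $\chi^{48}$-typical costs at least $\chi^{144}\varepsilon^2\ell^2\ge\chi^7\mathsf u$.
If there are too many impure small squares, then $j:=\lceil\chi^4\ell/4\ell_0\rceil$ of them are disjoint, and these can be chosen in at most $P^j$ ways.
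By Lemma \ref{lem:persist}, a small square in which the configuration is $\chi$-typical is pure.
We apply Proposition \ref{prop:upper} to these $j$ squares, and Corollary \ref{cor:upper} to the rest of $Q_\blk$.
This gains $j\chi^3\varepsilon^2\ell_0^2\ge\frac14\chi^7\mathsf u$, and all the errors are much smaller.

2. Pure small squares that overlap in half of their area have the same sign.
So all the rows and columns of small squares that contain no impure square have a common sign $s$.
They contain all but a fraction $C\chi^8$ of the small squares.
By Lemma \ref{lem:persist}, applied in $Q_\blk$ and averaged over $y$, the points of these squares where $s(v)\ne s$ make up a fraction $\lesssim\chi^{12}$ of $Q_\blk$.

3. The deterministic part of $\mathcal C(T)$ is $\lesssim\chi^9\mathsf u$.
By symmetry, it suffices to consider \eqref{cost} for the bottom side.
Each $v_k$ is uniformly distributed in a translate of $\blk$ that lies well inside $Q_\blk$.
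Every center that enters $\omega_k$ belongs to a square containing a point of $v_k+\Z^2$.
So, by \eqref{short} and Lemma \ref{lem:rigid}, the mean of $\omega_k$ is $\lesssim P^{-0.3}+\theta t_0\lesssim P^{-0.3}$.
The terms $\omega_k$ and the rounding therefore contribute $\lesssim P^{0.7}\ell$ to the two sums in \eqref{cost}.

It remains to bound the second sum with $y_k$ replaced by $\Phi_k$.
Let $\eta=\chi^{48}$, $t=2^jt_0$ and $\nu=\theta t$.
The terms with this value of $j$ contribute at most $CP^{3/4}\ell\,\nu^{-1/2}$ times the mean of
\[
\norm{\phi_2(v+tMe_1)-\phi_2(v)+\nu}.
\]
If $\nu>\eta^{-1/3}$, this contribution is at most $C\eta^{1/6}\mathsf u$.
Otherwise, $v+tMe_1$ is within distance $1+\nu$ of $v+te_1$.
By \eqref{drift}, Lemma \ref{lem:rigid} and item 2, the mean is then
\[
\lesssim\eta^{1/2}(\nu^{2/3}+\nu^{4/3})+(1+\nu)P^{-0.46}+\chi^8\min(1,\nu)\lesssim(\eta^{1/6}+\chi^8)\nu^{1/2}.
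\]
Since $\eta^{1/6}=\chi^8$ and there are $O(\log P)$ values of $j$, the claim follows.
\end{proof}

\section{Long-range order}\label{sec:PS}

\subsection{Stability of the two phases}

As in Zahradn\'ik's version of Pirogov-Sinai theory \cite{PS75,Za84}, we define a candidate free energy and prove by induction that nothing does better.
Since we cannot use a cluster expansion, we define the candidate variationally.
Let
\begin{equation}\label{deff}
\delta:=\chi^{7.5}\mathsf u,\qquad f:=\inf_K\frac{\log Z(K)+\delta|\partial K|}{|K|},
\end{equation}
where $K$ runs over the polygons.
Note that $\delta$ is much larger than the mean cost of a cut, and much smaller than the cost of a bad block.
By \eqref{mult}, Lemma \ref{lem:lower} and Corollary \ref{cor:upper}, $|f-f_0|\ell^2\le\chi^9\mathsf u$.

We mark with a hat the quantities from which the bulk term has been removed: $\hat Z(D):=e^{-f|D|}Z(D)$, $\hat W(D;\mathcal A):=e^{-f|D|}W(D;\mathcal A)$, and $\hat{\mathcal F}_\mu(D):=\mathcal F_\mu(D)-f|D|$.
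Then,
\begin{equation}\label{hats}
\log\hat Z(K)\ge-\delta|\partial K|,\qquad
\log\hat W(\text{block or tile})\le\delta,\qquad
\log\hat W(Q_\blk;\blk\text{ is bad})\le-c\chi^7\mathsf u.
\end{equation}

Given a finite set $U$ of blocks, let $\bar U:=\bigcup_{\blk\in U}Q_\blk$, and let $\partial U$ be the set of blocks of $U$ within distance $2$ of $U^c$.
We say that a set of blocks is \emph{$k$-connected} if it is connected by steps of length at most $k$.
The \emph{contours} are the $4$-connected components of the set of bad blocks.
There are at most $C^k$ sets of $k$ blocks that are $4$-connected and contain a given block.

\begin{lemma}\label{lem:separate}
Let $U$ be a $2$-connected set of blocks, finite or not, such that $\partial U$ is good.
If $\blk,\blk'\in U$ are not good with the same sign, then there is a contour $\Gamma$ of the bad blocks of $U$ that lies within distance $C|\Gamma|$ of $\blk$ or $\blk'$.
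\end{lemma}

\begin{proof}
We may assume that both blocks are good.
Join two blocks by an edge if they are within distance $2$.
By item 2 of Proposition \ref{prop:peierls}, $\blk$ and $\blk'$ are separated in this graph by $U^c$ together with the bad blocks.
The cycle space of the graph is generated by triangles, so a minimal separating subset is connected \cite{Ti13}.
No bad block of $U$ is adjacent to $U^c$, and $U^c$ alone does not separate $\blk$ from $\blk'$.
So this subset lies in one contour, which is infinite or has $\blk$ or $\blk'$ in its bounding box.
\end{proof}

\begin{proposition}[stability]\label{prop:stable}
For every finite set $U$ of blocks,
\begin{equation}\label{stable}
\log\hat W(\bar U;\partial U\text{ is good})\le10\delta|\partial U|.
\end{equation}
\end{proposition}

Before proving this, let us note how it is used.
Let $A\subset U$, and let $U'$ be obtained by removing from $U$ the blocks within distance $2$ of $A$.
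Among any $j$ given blocks of $A$, at least $j/9$ have disjoint sets $Q_\blk$.
These sets are disjoint from $\bar U'$, and the rest of $\bar U$ consists of at most $49|A|$ blocks.
Moreover, $|\partial U'|\le|\partial U|+81|A|$.
So, if \eqref{stable} holds for $U'$, then, by \eqref{mult} and \eqref{hats},
\begin{equation}\label{remove}
\log\hat W(\bar U;\text{these $j$ blocks are bad and $\partial U'$ is good})\le10\delta|\partial U|+C\delta|A|-c\chi^7\mathsf uj.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Suppose that $U$ is a counterexample with the fewest blocks.
We will use it to improve on \eqref{deff}.
By \eqref{mult}, $U$ is $2$-connected.
Fix $\blk_0\in\partial U$.
After exchanging the coordinates if necessary, we may assume that the configurations in which $\partial U$ is good and $\blk_0$ has sign $+$ carry at least half of the weight in \eqref{stable}.
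Let $\mu$ be the weight on these configurations, normalized to be a probability measure.
\medskip

\emph{Step 1: $\mu$ is in the $+$ phase.}
If $\Gamma$ is a contour, then the set $\partial U'$ associated with $A=\Gamma$ is good.
By minimality, \eqref{remove} applies, with $j=|\Gamma|$.
Since $U$ violates \eqref{stable},
\[
\mu(\Gamma\text{ is a contour})\le2e^{(C\delta-c\chi^7\mathsf u)|\Gamma|}\le e^{-P^2|\Gamma|}.
\]
By Lemma \ref{lem:separate}, each block of $U$ is good with sign $+$ with probability at least $1-e^{-P}$.
\medskip

\emph{Step 2: passing to a polygon.}
Take a uniformly shifted grid of tiles, and let $K$ be the union of those whose center lies in a block of $U$.
A block contains at most one center, and the tiles that have a side on $\partial K$ are centered in $\partial U$.
So $|\partial K|\le4|\partial U|$.
By Step 1, item 3 of Proposition \ref{prop:peierls} and the bound $\mathcal C\le P^3$, we can fix the shift so that
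\begin{equation}\label{meancost}
\sum_{T\subset K}\E_\mu\,\mathcal C(T)\le\frac\delta3|U|,\qquad
\sum_{T\text{ centered in }\partial U}\E_\mu\,\mathcal C(T)\le\delta|\partial U|.
\end{equation}
The quantity $\Ent_\mu(\bar U)-P\E_\mu\vac(\bar U)$ is the logarithm of the weight by which we normalized $\mu$.
By Corollary \ref{cor:upper}, $\log\hat W(\bar U\setminus K)\le\delta|\partial U|$.
So subadditivity gives
\begin{equation}\label{gain}
\hat{\mathcal F}_\mu(K)\ge8\delta|\partial U|.
\end{equation}
Since $\hat{\mathcal F}_\mu(K)\le\delta\#K$, we have $|\partial U|\le\#K$.
In addition, $K$ covers the blocks of $U\setminus\partial U$.
Therefore, $|U|\le3\#K$.
\medskip

\emph{Step 3: inserting copies of $K$.}
Let $K'$ be any polygon, which we may take on the same grid as $K$, and measure translations in units of this grid.
Let $N$ be larger than twice the diameter of $K$ in these units.
Consider the copies $K+y$, where $y$ runs over a uniformly chosen coset of $N\Z^2$, and let $K''$ be the part of $K'$ that they do not cover.
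By \eqref{mult} and \eqref{hats},
\[
\log\hat Z(K')\ge\sum_y\log\hat Z(K\cap(K'-y))-\delta|\partial K''|.
\]
A side of $\partial K''$ is either a side of $\partial K'$ whose inner tile is not covered, or a side of the boundary of a copy whose outer tile is in $K'$.
Averaging over the coset, we obtain
\begin{equation}\label{insert}
N^2\left(\log\hat Z(K')+\delta|\partial K'|\right)\ge\sum_{y\in\Z^2}\log\hat Z(K\cap(K'-y))+\delta|\partial K'|\#K-\delta|\partial K|\#K'.
\end{equation}
We apply Proposition \ref{prop:cut} to each term of the sum.
The sets $K\cap(K'-y)$ cover each tile of $K$ exactly $\#K'$ times, so \eqref{shearer} applies.
A tile of $K$ that has a side on $\partial K$ is charged at most $\#K'$ times on that account, and any tile of $K$ is charged at most $|\partial K'|$ times on account of $\partial K'$.
By \eqref{meancost} and \eqref{gain},
\[
\sum_y\log\hat Z(K\cap(K'-y))\ge7\delta|\partial U|\#K'-\delta|\partial K'|\#K.
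\]
Inserting this into \eqref{insert}, and using $|\partial K|\le4|\partial U|$, we find
\[
\log\hat Z(K')+\delta|\partial K'|\ge3\delta N^{-2}\#K'
\]
for every polygon $K'$.
This contradicts the definition of $f$ as an infimum.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]\makeatletter\def\@currentlabel{\ref{thm:main}}\makeatother\label{thm:crystal}
Let $\mu$ be an ergodic translation-invariant Gibbs measure.
Let $U$ be a square of $n\times n$ blocks, and let $C_P$ denote constants that may depend on $P$, but not on $n$.
The region $\bar U$ contains a polygon $K$ at distance at least $1$ from its boundary, with $|\bar U\setminus K|+|\partial K|\le C_Pn$.
For any boundary condition, the partition function in $\bar U$ is at least $e^{P|K|}Z(K)$.
Furthermore, the number of centers in $\bar U$ is within $C_Pn$ of $|\bar U|-\vac(\bar U)$.
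So, by \eqref{hats}, every event $\mathcal A$ that depends on $X\cap\bar U$ satisfies
\begin{equation}\label{dlr}
\mu(\mathcal A)\le e^{C_Pn}\hat W(\bar U;\mathcal A).
\end{equation}

Fix $1\le k\le n$.
Consider the set formed by $\partial U$ and the bad blocks of $U$, and let $A$ be the union of its $4$-connected components that have at least $k$ blocks.
Then $A\supset\partial U$, all the blocks of $A\setminus\partial U$ are bad, and the associated set $\partial U'$ is good.
By \eqref{dlr}, Proposition \ref{prop:stable} and \eqref{remove},
\[
\mu(A=A_0)\le e^{C_Pn-2P^2|A_0|}
\]
for every $A_0$.
Summing over the families of components,
\[
\E_\mu e^{P^2|A|}\le\exp\Big(C_Pn+n^2\sum_{j\ge k}C^je^{-P^2j}\Big).
\]
By Jensen's inequality, $\E_\mu|A|\le C_Pn+n^2e^{-Pk}$.
Letting $n\to\infty$ and using translation invariance, we conclude that a given block belongs to a contour with at least $k$ blocks with probability at most $e^{-Pk}$.

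We now apply Lemma \ref{lem:separate} to the set of all blocks.
It shows that any two blocks are good with the same sign with probability at least $1-e^{-P/2}$, whatever the distance between them.
Let $q_\pm:=\mu(s(0)=\pm)$.
We average over the second block in a large region, and use the ergodic theorem and item 2 of Proposition \ref{prop:peierls}.
This gives $1-q_+^2-q_-^2\lesssim\chi^8$.
Hence, there is a sign $s$ with $1-q_s\lesssim\chi^8$.

Since a block is good with probability at least $1-e^{-P}$, translation invariance turns \eqref{drift}, with $\eta=\chi^{48}$, and Lemma \ref{lem:rigid} into bounds on expectations at $v=0$.
This proves \eqref{main} when $t\ge t_0$ is a multiple of $m$.
Any other $t\le1/\theta$ is within $t_0$ of such a value, and the resulting error is $\lesssim t_0P^{-0.46}$, by the bound on $o_k$.

Finally, the mirror image of $\mu$ is an ergodic Gibbs measure with sign $-s$, and \eqref{main} at $t=1/4\theta$ distinguishes the two.
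\end{proof}

\appendix

\section{Non-crossing random walks}\label{app:walks}

We use two standard facts.
The first is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT76}.
A random walk $\xi$ whose steps are centered, have unit variance and have exponential moments can be coupled to a Brownian motion $\beta$ in such a way that
\[
\mathbb P\Big(\max_{i\le n}|\xi(i)-\beta(i)|>C\log n+x\Big)\le Ce^{-cx}.
\]
The second concerns the operator $-\frac12\Delta$ with Dirichlet conditions on $\{0<x_1<\dots<x_k<L\}$.
Its ground state is proportional to $|\det(\sin(\pi ix_j/L))_{i,j}|$, and its lowest eigenvalue is
\begin{equation}\label{fermi}
\frac{\pi^2}{2L^2}\sum_{i=1}^ki^2.
\end{equation}
Recall that $n_*=m^3\lceil P^{1/2}\rceil$, and let $\mathsf e$ be an exponential variable of mean $1$.

\begin{lemma}\label{lem:walkupper}
Let $Y_0,\dots,Y_m$ be random walks with independent steps distributed as $\mathsf e-1$, whose initial vector is independent of the steps and has density at most $1$.
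Let $\mathcal E$ be the event that $|Y_j(i)|\le P$ for all $j$ and $i<n_*$, and that, for some sign $s$, all but at most $P^{0.45}$ times $i<n_*$ satisfy $s(Y_{j+1}(i)-Y_j(i))\ge-6P\gamma$ for all $j$.
Then
\begin{equation}
\E\exp\left(\mathbf 1_{\mathcal E}\sum_{i<n_*}\frac{\pi^2}6\frac{(m-1)^3}{(|Y_m(i)-Y_0(i)|+P^{1/4})^2}\right)\le P^{Cm}.
\end{equation}
\end{lemma}

\begin{proof}
Couple the walks to Brownian motions $\beta_j$ with the same initial points.
With probability at least $1-\exp(-P^{0.009})$, we have $|Y_j(i)-\beta_j(t)|\le P^{0.23}$ whenever $|t-i|\le2P^{0.45}$.
The exponent is at most $Cm^6$, so the exceptional event is negligible.

Otherwise, on $\mathcal E$ with $s=+$, the process $x_j(t):=\beta_j(t)+3jP^{0.23}$ stays in the chamber $\{x_0<\dots<x_m\}$ for $t\le n_*$.
It starts and ends in $[-2P,2P]^{m+1}$, and, for $t\in[i,i+1]$,
\[
x_m(t)-x_0(t)\le|Y_m(i)-Y_0(i)|+P^{1/4}.
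\]
So the exponent is at most $\int_0^{n_*}\tilde V(x(t))\,dt$, where $\tilde V(x)$ is the minimum of $2m^3\varepsilon^2$ and $\frac{\pi^2}6(m-1)^3(x_m-x_0)^{-2}$.
Freezing $x_0$ and $x_m$, and applying \eqref{fermi} to the other $m-1$ coordinates, we see that $-\frac12\Delta-\tilde V\ge0$ with Dirichlet conditions on the chamber.
Its semigroup is therefore a contraction on $L^2$.
By the Feynman-Kac formula, this case contributes at most the volume $(4P)^{m+1}$.
The case $s=-$ is identical.
\end{proof}

\begin{lemma}\label{lem:walklower}
Let $A:=P\theta$ and $\frac12\le\kappa\le\frac32$.
Let $\xi_1,\dots,\xi_N$ be independent random walks with steps $\kappa(\mathsf e-1)$, started at arbitrary points of $[-A/10,A/10]$.
With probability at least
\begin{equation}
\exp\left(-\left(\tfrac12\kappa^2\alpha^2+C/m\right)\varepsilon^2Nn-CA(N+n)\right),
\end{equation}
$jA+\xi_j(i)$ is increasing in $j$ and $|\xi_j(i)|\le mA$ for all $i\le n$, and $|\xi_j(n)|\le A$.
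\end{lemma}

\begin{proof}
Split the walks into groups of $m$, and time into periods of length $n_*$.
For the leftover walks, and during the leftover time, we require that $|\xi_j|<A/2$.
By Donsker's theorem, this costs at most a constant factor per walk and per $A^2$ steps, which is covered by the term $CA(N+n)$.

For one group and one period, let $Y_j:=(j-\frac12)A+\xi_j$, $1\le j\le m$.
We require that $0<Y_1<\dots<Y_m<mA$ throughout, and that $|\xi_j|\le A/10$ at the end, so that the argument can be repeated.
Except with probability $\exp(-cP^{0.1})$, the walks $Y_j$ stay within $P^{0.1}$ of Brownian motions $\beta_j$ of variance $\kappa^2$.
Let $x_j:=(\beta_j-2jP^{0.1})/A$ and $L:=m-(2m+1)P^{0.1}/A$.
It suffices that $x$ stay in $\{0<x_1<\dots<x_m<L\}$, and end in the cube $G$ of radius $1/20$ around $(j-\frac12)_j$.
After rescaling time, $x$ is a standard Brownian motion run for a time $\mathsf t:=\kappa^2n_*/A^2$, which is of order $m^3$.

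Confining each $x_j$ to within $1/3$ of $j-\frac12$, we see that the density of the killed process at time $1$ is at least $e^{-Cm}$ on $G$.
By the spectral theorem, the probability that we need is then at least $e^{-Cm-\mathsf tE}(\int_G\psi)^2$, where $\psi$ is the normalized ground state and $E=\frac{\pi^2}6m(1+O(1/m))$ by \eqref{fermi}.
With $\vartheta_j:=\pi x_j/L$,
\[
\psi=(2/L)^{m/2}\,2^{m(m-1)/2}\prod_j\sin\vartheta_j\prod_{j<k}|\cos\vartheta_j-\cos\vartheta_k|,
\]
which is at least $m^{-Cm^2}$ on $G$.
Since $\pi^2/6A^2=\alpha^2\varepsilon^2/2$, the probability is at least $\exp(-(\frac12\kappa^2\alpha^2+C/m)\varepsilon^2mn_*)$.
This is much larger than the probability that the coupling fails.
\end{proof}

\section{Summary of the scales}\label{app:summary}

\begin{center}
\begin{tabular}{lll}
Quantity&Order&Role\\\hline
$\gamma$&$P^{-0.99}$&largest linked gap\\
$\theta$&$P^{-3/4}$&angle of the pattern\\
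$\varepsilon^2$&$P^{-1/2}$&free energy of the pattern, per particle\\
$m$&$P^{0.001}$&number of rows in a bundle\\
$t_0$&$P^{0.3}$&width of a step of the profile\\
$\ell_0$&$P^{5/4}$&distance over which the sign persists\\
$\ell$&$\chi^{-150}\ell_0$&side of a block, with $\chi=P^{-10^{-6}}$\\
$\chi^8\mathsf u$&$\chi^8P^{3/4}\ell$&mean cost of cutting through a good block\\
$\delta$&$\chi^{7.5}P^{3/4}\ell$&boundary allowance in \eqref{deff}\\
$\chi^7\mathsf u$&$\chi^7P^{3/4}\ell$&cost of a bad block
\end{tabular}
\end{center}

\end{document}
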